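# Near-regular matroids can be recognized in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Truemper deduced from Seymour's Decomposition Theorem that one can decide in polynomial time whether a matroid given by a rank oracle is regular. No decomposition theorem is known for near-regular matroids. Mayhew, Whittle and Van Zwam showed that the natural candidate is false, and conjectured that the class is polynomial-time recognizable nonetheless. We prove their conjecture. The algorithm is deterministic and uses no decomposition into basic classes. In particular it recognizes regular matroids without Seymour's theorem.

## 1 Introduction

A class of matroids is *polynomial-time recognizable* if membership can be decided in polynomial time, given only a rank oracle. Seymour [22] proved that the graphic matroids form such a class and that the binary matroids do not. The main positive result rests on his decomposition of regular matroids [21]:

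**Theorem 1.1** (Truemper [23]). *Regular matroids are polynomial-time recognizable.*

A matroid is *near-regular* if it is representable over all fields with at least three elements. Three fields suffice:

**Theorem 1.2** (Whittle [26]). *A matroid is near-regular if and only if it is representable over* GF(3), GF(4) *and* GF(5).

Whittle asked for a decomposition theorem for this class. Mayhew, Whittle and Van Zwam [14] showed that 1-, 2- and 3-sums of the expected basic classes are not enough, but they retained the algorithmic goal:

**Conjecture 1.3** ([14]). *Near-regular matroids are polynomial-time recognizable.*

Several results bear on this. Hall, Mayhew and Van Zwam [12] found the excluded minors. Geelen and Whittle [10] gave short certificates for non-representability over prime fields. Král' [13] solved representability problems for represented matroids of bounded branch-width. Geelen, Gerards and Whittle have announced a structure theory that yields minor testing for matrices over a finite field (see [7]). Even that does not address rank oracles, since the matroid may differ from the matrix that appears to represent it in a single basis. For this reason dyadic matroids are not polynomial-time recognizable [14]. We prove the following.

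**Theorem 1.4.** *There is a deterministic polynomial-time algorithm that, given a rank oracle for a matroid $M$, decides whether $M$ is near-regular.*

The algorithm builds candidate representations and tests whether they agree with $M$. It removes elements one at a time, hoping to retain any disagreement. Call an element *forced* if deleting it, or contracting it, destroys all disagreement. Our structural result, Theorem 3.1, says that every large set of forced elements contains one whose wrong removal lowers the connectivity between two sets of the others. Removals that respect connectivity can therefore go wrong only a bounded number of times, and those times can be guessed. Theorem 3.1 plays the role that the vital linkage theorem [20] plays for graphs. The connection between forced elements and relaxations of circuit-hyperplanes appears in Geelen and Hoersch [8].

Section 2 collects the tools we cite. Section 3 states Theorem 3.1. Section 4 studies repetitive submatrices, and Section 5 proves the theorem. The algorithm is in Section 6, and Section 7 discusses what remains open. Our notation follows Oxley [16].

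## 2 Preliminaries

### 2.1 Connectivity

Let $\lambda_N(Z)=r(Z)+r(E-Z)-r(N)$, and let $\kappa_N(S,S')$ be the minimum of $\lambda_N(Z)$ over $S\subseteq Z\subseteq E-S'$. A *removal* of $x$ is its deletion or contraction, and the result is written $N\circ x$. We use the following standard fact.

**(2.1)** A removal inside $Z$ that does not change $\lambda(Z)$ does not change the connectivity of any set disjoint from $Z$.

**Theorem 2.1** (Tutte's Linking Theorem, see [5]). *For disjoint $S,S'$, there is a minor of $N$ on $S\cup S'$ in which $\lambda(S)=\kappa_N(S,S')$, and whose restrictions to $S$ and $S'$ are those of $N$.*

**Definition 2.2.** A removal of $x\in P$ is *harmless for $P$* if it preserves $\kappa(S,S')$ in $N/C\backslash D$, for every partition $(S,S',C,D)$ of $E-P$.

Such a removal preserves $\kappa(S,S')$ whenever $S,S'$ avoid $P$. It remains harmless after removals outside $P$, and after removals that are harmless for $P-x$.

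### 2.2 Tangles

A *tangle of order $\theta$* declares one of $Z$, $E-Z$ *small*, and the other *large*, whenever $\lambda(Z)<\theta$. No three small sets cover $E$, and no singleton is large. We recall some facts from [6, 19].

A tangle defines a matroid, in which the rank of $S$ is the least connectivity of a small superset of $S$, or $\theta$ if there is none. If this rank is less than $\theta$, then the closure of $S$ is small and its connectivity equals the rank. A tangle of a minor *induces* a tangle of $N$. Restricting a tangle to sets of smaller connectivity gives a *truncation*. If there is no tangle of order $\theta\geq2$, then there is a branch-decomposition displaying only sets with $\lambda<\theta$. The last fact holds for all connectivity functions that are at most 1 on singletons.

**Lemma 2.3.** *Let $S$ have rank less than $\theta-1$ in a tangle $\mathcal T$ of order $\theta$, and let $x$ lie outside its closure. Then both removals of $x$ are harmless for $E-S$. If $\mathcal T$ is induced by a tangle of $N\circ x$, then $S$ has the same rank in that tangle.*

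*Proof.* Let $Z$ be the closure of $S$. Suppose that a removal of $x$ lowers $\kappa$ in a minor $N'$ as in Definition 2.2. Then there is a minimum separation $(Y_1,Y_2)$ of $N'$ in which $x$ can be put on either side. Take $x$ to belong to both sets. By submodularity of $r$ and $r^*$,
$$\lambda_N(Z\cup Y_i)-\lambda_N(Z)\le\lambda_{N'}(Y_i)-\lambda_{N'}(Y_i\cap Z)\le0 .$$
So both sets $Z\cup Y_i$ are large. Their complements and $Z\cup x$ are three small sets covering $E$, a contradiction.

For the second statement, the rank cannot increase. If it decreased, then adding $x$ to a set witnessing this would put $x$ in $Z$. ∎

**Theorem 2.4** (Geelen, Gerards and Whittle [6]). *For each $n$, every tangle of sufficiently large order in a ternary matroid has a truncation induced by the natural tangle of an $n\times n$ grid minor.*

**Theorem 2.5** (Geelen [4]). *Every element $x$ has a removal such that distinct tangles of $N\circ x$ of the same order induce distinct tangles of $N$.*

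**Theorem 2.6** (Grohe and Schweitzer [11]). *For fixed $\theta$, one can in polynomial time list the tangles of order at most $\theta$ and test membership in them. One can also find the smallest set of minimum connectivity that is large in one given tangle and small in another.*

Tangle ranks are then computable too. Every set of connectivity less than $\theta$ is a minimum separation between two sets of size less than $\theta$. So it suffices to try all such pairs and test the smallest minimum separations that contain the given set.

### 2.3 Matrices

**Theorem 2.7** (Ding, Oporowski, Oxley and Vertigan [3]). *A matrix over a finite set with sufficiently many distinct columns has, after permuting rows and columns, a $k\times k$ submatrix that is constant above, on, and below the diagonal, the three constants not all being equal.*

Let $\zeta$ be a primitive cube root of unity. The ring $\mathbb Z[\zeta]$ maps onto GF(3) and GF(4), and its six units correspond to the elements of $\mathrm{GF}(3)^*\times\mathrm{GF}(4)^*$. So a ternary and a quaternary matrix with the same support have a unique common *lift* whose nonzero entries are units. The next lemma is a variation on [17, 26].

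**Lemma 2.8.** *Suppose that corresponding subdeterminants of the two matrices vanish simultaneously, with at most one exception, which has size $2\times2$. Then the subdeterminants of the lift are zero or units, except that the exceptional one has norm $3$ or $4$.*

*Proof.* A difference of two units is zero, a unit, or of norm 3 or 4. In the last two cases it vanishes in exactly one of the fields. Now evaluate any non-exceptional determinant of size at least 2 by pivoting, starting in a line that avoids the exceptional submatrix. By induction all entries remain zero or units. ∎

## 3 Witnesses, cores and patterns

A *system* consists of four matroids $N,M_4,M_5,M$ on one ground set. The first three are given by matrices over GF(3), GF(4) and GF(5), and $M$ is arbitrary. Minors are taken simultaneously, and connectivity refers to $N$. The system *agrees* if the four matroids are equal, in which case they are near-regular.

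A system is *rooted* at distinct elements $e,f$ if it agrees after deleting $e$, and also after contracting $f$. In a rooted system that does not agree, another element $x$ is *forced* if one of its removals, the *wrong* one, makes the system agree. Until Section 6, $N\circ x$ denotes the wrong removal.

**Theorem 3.1.** *There is a constant $c$ with the following property. If $T$ is a set of $c$ forced elements in a rooted system that does not agree, then there are $t\in T$ and disjoint $S,S'\subseteq T-t$ with $\kappa_{N\circ t}(S,S')<\kappa_N(S,S')$.*

### 3.1 Witnesses

Consider such a system. The four matroids have equal rank, since $e$ is a coloop in all or none of them. A *witness* is a set $X$ that is a basis of some of them but not all. It contains $e$ and avoids $f$. In all four matroids $X-e$ is independent and $X\cup f$ is spanning, so $(X-e)\cup f$ is a common basis.

The four fundamental matrices of this basis have the same support, except at the *root entry* $(f,e)$. Any other row is *generic* if it is nonzero in column $e$. Any other column is generic if it is nonzero in row $f$. The remaining lines are *null*. Contracting a row or deleting a column, other than $e$ and $f$, retains the witness. The opposite removal is the one we call wrong.

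A pivot on a nonzero entry of a null line is *degenerate*. It does not change whether the root entry is zero in any of the matroids, so it yields another witness. Hence a forced column is zero in all null rows. It is also generic, since it is not a loop.

The *core* of $X$ is the system obtained by contracting the null rows and deleting the null columns. Scale so that row $f$ and column $e$ are 1 on generic lines, and let $A$ be the matrix of $N$ on the generic rows and columns. A core is *proper* if the root entry of $N$ is zero or does not occur in $A$.

If some witness is dependent in $N$, then we use only such witnesses. Otherwise all cores are proper, since pivoting on an entry equal to the root entry would produce such a witness. **From now on all cores are proper.**

### 3.2 Patterns

The following notions are modelled on letter graphs [18]. A *pattern* consists of finitely many row letters and column letters, and two matrices $U,W$ indexed by them. Two letters are *adjacent* if $U$ and $W$ differ at that position. Two letters are *equivalent* if they have the same line in $U$ and the same line in $W$.

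A *layout* of the pattern in a core is a sequence of *cells*. Each cell is a set of generic elements labelled by letters, in which all letters occur. We require $A_{rc}=U_{rc}$ if row $r$ is in an earlier cell than column $c$, and $A_{rc}=W_{rc}$ if it is in a later cell. Elements may be repeated, as we can add series and parallel copies. By Ramsey's theorem, every long sequence of tuples of bounded size has a long subsequence that is a layout, with one letter per coordinate and the same matrix in each cell. We call this *homogenizing*.

We draw an arc $r\to c$ if $A_{rc}\neq W_{rc}$, and an arc $c\to r$ if $A_{rc}\ne U_{rc}$. Between different cells, arcs join adjacent letters and point forward.

A *word* $w$ is a sequence of letters. Taking its letters from successive cells, together with $e$ and $f$, gives a core with ternary matroid $N_w$.

A pattern with a distinguished column letter $z$ is *realizable* if it has arbitrarily long layouts in which the elements of letter $z$ are forced. The letters connected to $z$ by paths of adjacent letters are called *main*.

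## 4 Realizable patterns

**Lemma 4.1.** *For large $m$, if a core has a forced column that is nonzero in $A$, then $A$ has no $m\times m$ submatrix whose off-diagonal entries all equal some $u$ and whose diagonal entries all differ from $u$.*

*Proof.* First, a ternary matrix $\left[\begin{smallmatrix}*&\mathbf 1^T\\ \mathbf 1&\pm I\end{smallmatrix}\right]$ with $I$ of order 13 is not near-regular. In a lift with border $\mathbf 1$, three diagonal entries would equal the same unit $g$. If $a$ is the corner entry, then $|a|\le1$ and $|a-3/g|\le 1$, which is impossible.

Let the submatrix have rows $a_j$ and columns $b_j$, and let $A_{rt}\neq0$ with $t$ forced. We may assume that the diagonal is constant, that $t$ has constant value $\gamma$ on the $a_j$, and that $r$ has constant value $\beta$ on the $b_j$. We find the matrix above, up to scaling, in a near-regular minor.

- If $u\ne0$ or $\gamma\neq0$, pivot on $(f,b_1)$ and use column $f$ or $t$ as the border, in $N\backslash e$.
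- If $u=\gamma=0$ and $\beta\ne0$, use row $r$ and column $e$, in $N/f$.
- If $u=\gamma=\beta=0$, pivot on $(f,t)$ and use row $r$ and column $e$, in $N/t$. ∎

### 4.1 Directed cycles

**Lemma 4.2.**

1. *For large $m$, no core with $N$ near-regular has a layout of length $m$ with a directed cycle in every cell.*
2. *Suppose that a pattern is a path of ten letters, and has arbitrarily long layouts in cores with $N$ quaternary. Then $N_w\circ x$ fails to be near-regular for some word $w$ and some element $x$ of $w$.*

*Proof.* In both cases Lemma 2.8 gives a lift, which we scale to have border $\mathbf 1$. If the root entry is zero, let $\hat A$ be the lift of $A$. Its *second differences* $\hat A_{rc}-\hat A_{rc'}-\hat A_{r'c}+\hat A_{r'c'}$ are subdeterminants up to sign, so they are zero or units.

If the root entry is nonzero, pivot on it and rescale. As the core is proper, all entries are now units, and all cross ratios are 1 or $(-\zeta)^{\pm1}$. In this case let $\hat A$ consist of the logarithms of the entries to base $-\zeta$, which lie in $\{0,\pm1\}$. Its second differences lie in $\{0,\pm1\}$, and their parities detect equality of entries of $A$.

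After homogenizing, $\hat A$ defines the same adjacencies and arcs as $A$. The values taken by the difference of two rows, or two columns, of $\hat A$ are pairwise at distance at most 1.

Let letters $g,g'$ have a common neighbour $h$, and let $\varphi$ be the difference of a line of letter $g$ and a line of letter $g'$. On elements of letter $h$, the function $\varphi$ takes a value $\gamma$ before both lines and a value $\gamma+\tau+\tau'$ after both. In between it takes the value $\gamma+\tau$ or $\gamma+\tau'$, according to which line comes first. Here $\tau,\tau'$ are units, and $\tau+\tau'$ is zero or a unit. Therefore:

**(4.1)** A value within distance 1 of both $\gamma+\tau$ and $\gamma+\tau'$ equals $\gamma$ or $\gamma+\tau+\tau'$. In particular, this holds for every value that occurs in both arrangements.

For (1), choose a shortest directed cycle in each cell. If it has length greater than 2, then it is an induced cycle of adjacent letters. Keep at most six consecutive elements of each cycle and homogenize.

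*Length 2.* The difference of two rows takes the values $\hat D-\hat W$ and $\hat U-\hat D$, where $\hat D$ is the entry within a cell. These are units whose sum is zero or a unit. So their distance is 2 or $\sqrt3$, a contradiction.

*Length 4.* Let the cycle be $g\to h\to g'\to h'\to g$, and take both lines from one cell. All three values of $\varphi$ on $h'$ satisfy (4.1). So $\tau+\tau'\ne0$, while the corresponding sum for $h'$ is zero. Exchanging the roles of $h$ and $h'$ gives a contradiction.

*Paths and 6-cycles.* Let $g_1,g_2,\dots$ be an induced path with at least six letters, or a 6-cycle, where $g_1$ is a row letter. Let $\tau_s$ be the entry between $g_s$ and $g_{s+1}$ when $g_s$ comes first, minus the entry when it comes second. Let $\varphi_s=g_{s-1}-g_{s+1}$, shifted by a constant so that $\gamma=0$, and put $\delta_s=\tau_{s-1}+\tau_s$.

The function $\varphi_s$ takes two values on $g_{s+2}$ and on $g_{s-2}$, so $\delta_s\neq0$ by (4.1). Hence $\tau_s/\tau_{s-1}=\zeta^{\pm1}$, and (4.1) gives $\tau_{s+1}=\tau_{s-2}=-\delta_s$. This is impossible if $\hat A$ is real, so the root entry is zero. Moreover, on $g_{s\pm2}$ the function $\varphi_s$ is 0 before $g_{s\pm1}$ and $\delta_s$ after it. On more distant letters it is constantly 0 or constantly $\delta_s$. Scale so that in GF(3) all $\tau_s$ are 1 and all $\delta_s$ are 2.

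For a path, we may assume that $\varphi_5(g_1)=0$, by reversing the layout if necessary. Take the word $g_6g_5g_4g_3g_2g_1$. For a 6-cycle, take one cell, labelled so that $g_{s+1}\to g_s$. In both cases add a row $g_5$ at the beginning and at the end. On the five rows, $(\varphi_3,\varphi_5)$ takes the values
$$(0,0),\quad(0,1),\quad(1,2),\quad(2,0),\quad(2,2).$$
In the dual of $N/e\backslash f$ these are affine points, and the three columns are the directions $(1,0)$, $(-1,1)$ and $(0,1)$. All eight points avoid the line $\varphi_5-\varphi_3=2$. So this matroid is AG(2,3) with a point deleted, which is not near-regular [12]. This proves (1).

For (2), put $\varepsilon_s=\varphi_s(g_{s+4})/\delta_s$ and $\varepsilon'_s=\varphi_s(g_{s-4})/\delta_s$. We record three relations.

- Computing the second difference of $g_{s-1},g_{s+1}$ against $g_{s+2},g_{s+4}$ in two ways gives $\varepsilon'_{s+3}=1-\varepsilon_s$.
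- The difference $\varphi_s+\varphi_{s+2}=g_{s-1}-g_{s+3}$ cannot take both values $\delta_s$ and $\delta_{s+2}$. Evaluating on $g_{s-2}$ and $g_{s+4}$ gives $\varepsilon'_{s+2}=1-\varepsilon_s$.
- If $|s-s'|\in\{5,7\}$, then $\varphi_s(g_{s'-1})-\varphi_s(g_{s'+1})$ lies in $\mathbb Z\delta_s\cap\mathbb Z\delta_{s'}=\{0\}$.

From $\varepsilon'_5=0$ we get $\varepsilon_3=\varepsilon_5=1$ and $\varepsilon'_7=\varepsilon'_9=0$.

Let $w'$ be a word in $g_5,\dots,g_{10}$ such that $N_{w'}/e\backslash f$ is not near-regular, ending in $g_6g_5$. Let $w=g_6g_5g_4g_3g_2g_1w'$. By the relations, $(\varphi_3,\varphi_5)=(2,2)$ on all rows of $w'$, and $\varphi_7=\varphi_9=0$ on the first three rows of $w$.

Adding constants to rows and columns of $A$ does not change $N_w/e\backslash f$. Use this to make the last row and column zero. The matrix becomes the direct sum of the matrix of $w'$ and
$$G=\begin{bmatrix}1&1&0\\2&0&0\\2&1&2\end{bmatrix},$$
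with rows $g_1,g_3,g_5$ and columns $g_2,g_4,g_6$. Now $G$ is invertible and $G\mathbf 1=2\cdot\mathbf 1$, so $\mathbf 1^TG^{-1}\mathbf 1=0$. Hence the wrong removal of these six elements leaves $N_{w'}/e\backslash f$. ∎

**Lemma 4.3.** *For each pattern there is an $m$ such that no layout of length $m$ has, in every cell, a directed cycle through an element $x$ with $N\circ x$ near-regular.*

*Proof.* Let $Y_j$ be a shortest directed cycle through such an element of cell $j$. Then $Y_j$ has only one partition into directed cycles. So $A-U$ and $A-W$ are both invertible on $Y_j$.

Remove the elements of $Y_j$ wrongly and the rest of the cell correctly. In the equations $\xi=A\eta$ that define $N$, this sets $\xi$ to zero on the rows of $Y_j$ and leaves $\eta$ free on its columns. Treat $e$ as a column with a letter of its own, placed last.

At any point of the layout, let $p$ and $q$ record the sums of $\eta$, letter by letter, to the right and to the left. If $(p,q)$ and $(p',q')$ are the values before and after cell $j$, then its equations can be written in either of the forms
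$$Up+Wq+(A-U)\eta=0,\qquad Up'+Wq'+(A-W)\eta=0 .$$
So $(p,q)\mapsto(p',q')$ is an invertible linear map.

These maps lie in a fixed finite group, so some interval of cells in the first half of the layout has product 1. Performing the removals in this interval leaves all other equations unchanged. Hence the core formed by the second half is a minor of some $N\circ x$, and is near-regular. This contradicts Lemma 4.2(1). ∎

### 4.2 Main letters

In a realizable pattern we may homogenize the matrix of $M_4$ as well, and fix both root entries. Each word then also determines a matroid $M_{4,w}$.

**Lemma 4.4.** *Consider a realizable pattern.*

1. *If $x$ is an element of a word $w$ and its letter is main, then $N_w\circ x=M_{4,w}\circ x$, and this matroid is near-regular.*
2. *A sufficiently long layout, with $z$ forced, is not accompanied by a null column that is constant on each letter and nonzero on a main letter.*

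*Proof.* (1) Use induction on the distance from $z$. Suppose that $x$ is a column, the other case being dual. Replace $x$ by three consecutive elements $x,y,x'$, where $x'$ has the letter of $x$, and $y$ has an adjacent letter closer to $z$. These form a triangle of $N$. They also form a triangle of $M_4$, because the two matroids agree after deleting $y$. So deleting $y$ and contracting $x,x'$ gives $N_w/x$ and $M_{4,w}/x$, and the claim follows from the claim for $y$.

(2) Restrict to a shortest path $z=g_0,\dots,g_d$ to a letter on which the null line is nonzero. Surround a word in $g_0,\dots,g_{d-1}$ by two elements of letter $g_d$, and pivot on the entry between the null line and the first of them. The word is unchanged, and the second element becomes a null line that is nonzero exactly on $g_{d-1}$. Repeating this produces a null row that is nonzero on a forced column. ∎

The next lemma uses Valiant's observation [24] that permanents are tractable modulo 4. Björklund and Husfeldt [1] used the same observation for two disjoint paths.

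**Lemma 4.5.** *There is a constant $c_0$ with the following property. Let $\hat H$ be an $r\times E$ matrix over $\mathbb Z[\zeta]$ whose maximal subdeterminants $\Delta_Y$ are zero or units, with exactly one exception $\Delta_X$. Suppose that $|\Delta_X|^2=3$, or that $\hat H$ is integral and $\Delta_X=\pm2$. Let $H$ be the reduction of $\hat H$ modulo 2. Then $L=H\operatorname{diag}(u)\bar H^T$ has nullity at most $c_0$ for all $u\in(\mathrm{GF}(4)^*)^E$.*

*Proof.* Consider GF(4)-valued functions on the $r$-subsets $Y$ of $E$ of the form
$$[Z\subseteq Y]\cdot\det H[R,Y-I]\cdot\det\bar H[R',Y-J],$$
where $I,J\subseteq Z$, $|Z|\le k$, and $R,R'$ are sets of rows. Say that a linear combination $F$ of these has *order $k$*.

By the Cauchy–Binet formula and inclusion–exclusion on $Z$, the sum $\sum_YF(Y)\prod_{y\in Y}u_y$ is a combination of determinants of matrices that differ from $L$ by rank at most $3k$. So it vanishes if the nullity of $L$ exceeds $3k$. It therefore suffices to show that the indicator function of $X$ has bounded order.

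Write $F\sim F'$ if $(F-F')/2$ is integral and has bounded order modulo 2. The difference between a permanent and a determinant is twice the sum over odd permutations. Modulo 2, that sum can be computed by summing over all inversions, which gives a function of order 2. Hence $|\Delta_Y|^2\sim|\operatorname{per}\hat H_Y|^2$. Let $\ell_y$ be the linear form given by column $y$.

*Norm 3.* Let $v$ range over $\{0,1,\zeta,\zeta^2\}^r$, and put $P_y=\ell_y(v)\overline{\ell_y(v)}$ and
$$K(Y)=(-1)^r\sum_v\prod_{y\in Y}P_y^2 .$$
Modulo 4, the sum counts the vectors in $\mathrm{GF}(4)^r$ on which no $\ell_y$ with $y\in Y$ vanishes. So $K(Y)\equiv1$ if $H_Y$ is invertible, and $K(Y)\equiv0$ otherwise.

*Norm 4.* Let $v,v'$ range over $\{0,1\}^r$, and put
$$P_y=(\ell_y(v)-1)\ell_y(v')+\binom{\ell_y(v)-1}{3},\qquad K(Y)=\sum_{v,v'}\prod_{y\in Y}P_y^2 .$$
The number $P_y$ is odd exactly when $\ell_y(v+2v')\equiv0\pmod4$. So $K(Y)$ is congruent modulo 4 to the size of the kernel of $\hat H_Y$ over $\mathbb Z/4$.

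In both cases $|\Delta_Y|^2-K(Y)\equiv2\,[Y=X]\pmod 4$. It remains to show that $K\sim|\operatorname{per}|^2$. Write $P_y^2=P_y+2\binom{P_y}2$ and expand. Modulo 4, the binomial term is used at most once. It is a sum of integer-valued functions, each of boundedly many variables, and we fix the values of those variables.

In the first case, summing over $v_i$ annihilates modulo 4 every monomial of degree at most 2 in $v_i,\bar v_i$, except $v_i\bar v_i$. The total degree is at most $2r$. In the second case a monomial survives only if it omits at most one variable, and each $P_y$ is linear in $v'$.

So in both cases, the terms with no binomial factor in which every variable appears exactly once give $|\operatorname{per}\hat H_Y|^2$, where $v_i$ and $\bar v_i$ count as separate variables. Every other surviving term has an even coefficient. In such a term, all but boundedly many factors contribute a product of two variables that occur nowhere else. Fix the exceptional factors, their contributions, and the exceptional variables. The remaining choices sum to a product of two permanents, which modulo 2 is a function of bounded order. ∎

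**Theorem 4.6.** *There is a constant $k_0$ such that every realizable pattern has at most $k_0$ pairwise inequivalent main letters.*

*Proof.* It suffices to bound the number of inequivalent neighbours of a main letter, and the length of an induced path starting at $z$.

Suppose that a main letter $b$, say a column letter, has many inequivalent neighbours. We may assume that they agree on $b$ and have distinct rows in $U$, the case of $W$ being symmetric. Apply Theorem 2.7 to get neighbours $a_i$ and column letters $b_i$, and put the $b_i$ at the end of a word.

If the constants above and below the diagonal are equal, then the pairs $a_i,b_i$ are cells with directed 2-cycles. Otherwise begin the word with the triples $a_{3j+2}\,b\,a_{3j}$, for $j=1,2,\dots$. We obtain a layout with cycles
$$a_{3j}\to b_{3j+1}\to a_{3j+2}\to b\to a_{3j}.$$
Both outcomes contradict Lemmas 4.3 and 4.4(1).

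Now restrict the pattern to an induced path starting at $z$, with $d$ row letters and $d$ column letters. By Lemma 4.4(1), $N_w$ and $M_{4,w}$ can differ only in the displayed witness $X$. If they do not differ, then $d<5$ by Lemma 4.2(2).

Suppose that they differ. Pivot on a nonzero entry of $A$ and apply Lemma 2.8. In the lift, only $\Delta_X$ is exceptional. If it has norm 4, then the fundamental matrix of $X$ has all entries of the form unit$/\Delta_X$, so its cross ratios $\rho$ satisfy $|1-\rho|\in\{0,2\}$. Thus the lift is integral after scaling. So Lemma 4.5 applies to $M_{4,w}$ for every $w$. We construct $w$ and $u$ with nullity at least $d/3-O(1)$, which bounds $d$. We may ignore $e$ and $f$.

Let $B,U,W$ now denote the quaternary matrices, and scale so that $\sigma=U-W$ is the $0$–$1$ matrix of the path. It is invertible. A kernel vector of $L$ is a solution of
$$u_r\xi_r=(B\eta)_r,\qquad \eta_c=u_c(\bar B^T\xi)_c .$$
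At each point of the word, let $p_a$ be the value that $B\eta$ would have in a row of letter $a$ inserted there. Define $q_b$ similarly from $\bar B^T\xi$. Passing a column of letter $b$ adds $u_cq_b\sigma_{\cdot b}$ to $p$. Passing a row of letter $a$ adds $u_r^{-1}p_a\sigma_{a\cdot}$ to $q$.

These are all the transvections for the symplectic form $q^T\sigma^{-1}p'+q'^T\sigma^{-1}p$ along a basis whose non-orthogonality graph is the path. They generate an irreducible group. By McLaughlin [15], an irreducible group generated by full transvection subgroups over a field other than GF(2) is a special linear or symplectic group. So every element of $\mathrm{Sp}(2d,4)$ arises from some $w$ and $u$.

Let $y$ and $x$ be the letter-by-letter sums of $\eta$ and $\xi$. Then $(p,q)$ starts at $\alpha(y,x)=(Uy,\bar W^Tx)$ and ends at $\beta(y,x)=(Wy,\bar U^Tx)$. Conversely, as $\sigma$ is invertible, every $(y,x)$ such that the word maps $\alpha(y,x)$ to $\beta(y,x)$ comes from a kernel vector.

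Both $\alpha$ and $\beta$ have rank $\operatorname{rank}U+\operatorname{rank}W\ge d$, so both are injective on some $d$-dimensional subspace. Within it, we greedily find a subspace of dimension at least $d/3$ whose two images are totally isotropic. By Witt's theorem some symplectic map takes $\alpha$ to $\beta$ on this subspace, as required. ∎

## 5 Forced elements and separations

### 5.1 Chains of separations

**Lemma 5.1.** *Fix an integer $\delta$ and a connected pattern with at least two letters. There are $\Delta$ and $m$ with the following property. Suppose that a sequence of cells obeys the pattern between cells more than $\delta$ apart, and that cell $j$ contains a forced column $z_j$. Then for all but $m$ indices $j$, the element $z_j$ lies on no directed cycle.*

*For such $j$, the set $P_j$ of elements from which $z_j$ can be reached contains all cells before $j-\Delta$ and avoids all cells after $j+\Delta$. For $Q\in\{P_j,P_j-z_j\}$, we have $A_{rc}=U_{rc}$ if $r\in Q$, $c\notin Q$, and $A_{rc}=W_{rc}$ if $r\notin Q$, $c\in Q$.*

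*Proof.* Choose $\Delta$ so that each element has a forward path to every element more than $\Delta$ cells later. Arcs go back by at most $\delta$ cells.

Given a cycle through $z_j$, start at its last vertex beyond cell $j+\Delta$, or at $z_j$ if there is none. Follow it until it reaches $z_j$ or a cell before $j-\Delta$. Forward paths complete this piece to a closed walk through $z_j$ that stays within $\Delta+\delta$ cells of $j$. Many such walks, far apart, contradict Lemma 4.3. The other statements follow because no arc enters $Q$. ∎

**Lemma 5.2.** *For each $\ell$ there is an $m$ with the following property. Let $S,S'$ be nonempty sets of forced columns with $\kappa(S,S')=\ell$. Let $S\subseteq Q_0\subset\dots\subset Q_m\subseteq E-S'$ with $\lambda(Q_j)=\ell$, and let $t_j\in Q_j-Q_{j-1}$ be forced columns. Then $\kappa_{N/t_j}(S,S')<\ell$ for some $j$.*

*Proof.* Suppose not. We claim that all $t_j$ can be contracted together without lowering $\kappa(S,S')$. Otherwise let $t_j$ be the first at which it drops. After the earlier contractions, $t_j$ is spanned by both sides of a minimum separation. By submodularity we may assume that one side contains $Q_{j-1}$. The earlier contractions did not change $\lambda(Q_{j-1})$, so the contracted set is skew to $E-Q_{j-1}$. Hence the same separation shows that $\kappa_{N/t_j}(S,S')<\ell$, a contradiction.

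Apply Theorem 2.1 in $N/\{t_1,\dots,t_m\}$. As long as there is a null line, both of its removals retain a witness, so we remove it as the linking minor prescribes. We end with a core in which the hypotheses, and our supposition, still hold. If all forced columns are zero in $A$, then $t_j$ is parallel to elements of $S$ and $S'$, a contradiction. So Lemma 4.1 applies.

At each $Q_j$, the lines on one side have at most $3^\ell$ distinct restrictions to the other side. Number these classes. Colour each pair $i<j$ by the following data: the entries between classes at $Q_i$ and at $Q_j$, the maps between the classes at the two separations, and the pairs of classes taken by elements of $Q_j-Q_i$. On a monochromatic subsequence, these pairs of classes serve as letters of a pattern, and it is obeyed between cells that are not consecutive.

By Lemma 4.1 there is a long interval of cells in which no arcs join non-adjacent letters. We may assume that many of its cells contain elements $t_j$ of the same letter $z$. Apply Lemma 5.1 to the component of $z$, obtaining an element $t=t_j$ near the middle and its set $P$.

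Consider sets $Q$ that differ from $Q_j$ only near $t$. Subtract from each line near $t$ a distant line that has the same letter and lies on the same side. This shows that $\lambda(Q)$ is a constant, plus the rank of $A-U$ on the nearby rows in $Q$ and columns outside $Q$, plus the corresponding rank of $A-W$. These matrices are block diagonal over the components of the pattern.

Make $Q$ agree with $P-t$ on the component of $z$, and with $Q_j$ elsewhere. If $z$ has no neighbours, take $Q=Q_j-t$. The blocks of this component are zero, whichever side $t$ is on. So
$$\lambda_N(Q)=\lambda_N(Q\cup t)=\lambda_{N\backslash t}(Q)\le\ell .$$
Thus $t$ is spanned by both sides, and $\lambda_{N/t}(Q)<\ell$, a contradiction. ∎

### 5.2 Well-linked sets

In a sequence $z_1,\dots,z_n$, a *$K$-window* is an interval of $2K+1$ terms. Its *halves* are its first and last $K$ terms.

**Lemma 5.3.** *For all $K$ and $b$ there is an $m$ with the following property. Let $z_1,\dots,z_n$ be forced columns. Suppose that, for each $i<n$, some generic row $s_i$ changes value along the sequence only between $z_i$ and $z_{i+1}$. Given $m$ disjoint $K$-windows and $b$ null columns, there is a set $P$ of generic elements that has connectivity at most $2k_0$ in the core, separates the halves of one of the windows, and avoids the supports of the null columns.*

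*Proof.* Take counterexamples with $m\to\infty$. Consider the patterns that have arbitrarily long layouts in them, with one element per letter in each cell, such that successive cells contain successive windows together with their rows $s_i$. Let $z$ be the letter of the centres. By Theorem 4.6 we can choose such a pattern $\Pi$ with the most inequivalent main letters. Fix $\delta$ so that each main element has a directed path, through a forced column, to every main element at least $\delta$ cells later.

Put $h=6\delta+3$. By Ramsey's theorem, we may assume that the matrices obtainable by adding one generic row and one generic column to $h$ cells do not depend on the choice of cells. So any such configuration can be copied into consecutive groups of cells. Homogenizing turns it into a cell of a pattern $\Pi'$, and for large $m$ this pattern is realizable.

By maximality, the $h$ copies of a main letter of $\Pi$ are equivalent in $\Pi'$, and every main letter of $\Pi'$ is equivalent to one of these. By Lemmas 4.1 and 4.3, the configuration has no arcs between non-adjacent letters, and no directed cycle through a forced column.

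Say that a generic line is *located at $j$* if its entries in cells $j$ and $j+1$ differ on some main letter. Write $a^j$ for the element of letter $a$ in cell $j$. For $j$ far from the ends, we claim the following, together with its analogue for columns.

**(5.1)** If row $r$ is located at $j$, then there is a main letter $a$ such that $A_{rc}=A_{a^jc}$ for every generic column $c$ not located within $3\delta$ of $j$.

Form $\Pi'$ from $r$, $c$, the first and last cells, and the cells $j-3\delta,\dots,j+3\delta$. The row $r$ is main in $\Pi'$, so it is equivalent to some $a$. It has an arc to, and an arc from, main elements of cells $j,j+1$. So it has no arc to the first cell and none from the last. Its entries there are therefore the rows of $a$ in $W$ and $U$. This determines the class of $a$ independently of $c$.

If $c$ is not adjacent to $a$ in $\Pi'$, then (5.1) holds. Otherwise let $v$ be the common entry of $c$ on $a^{j-2\delta},\dots,a^{j+2\delta}$. If $A_{rc}\neq v$, then $a^{j+2\delta}\to c\to r$ or $r\to c\to a^{j-2\delta}$. Either path completes a directed cycle through a forced column. This proves (5.1).

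If one of the null columns met rows located at arbitrarily many positions, we could add those rows to the cells, homogenize, and contradict Lemma 4.4(2). So there is a long interval of positions at which no row in these supports is located.

Let $V$ be the set of elements located in this interval, and assign each to its cell and letter. By (5.1), $V$ obeys the pattern between distant cells. Also by (5.1), the entries between an element of $V$ and the elements outside $V$ depend only on its letter, away from the ends of the interval.

Lemma 5.1 gives centres with sets $P_i\subset P_l$, far from each other and from the ends. Put $P=P_l-P_i$. The entries between an element of $P$ and the elements outside $P$ depend only on its letter, so $\lambda(P)\le2k_0$. The rows $s_i$ make each window a directed path. Hence $P$ contains the second half of window $i$ and avoids the first half. ∎

The next lemma does not involve systems. Its first step follows Geelen and Nelson [9].

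**Lemma 5.4.** *Let $K\ge12$ and $m$ be given. Let $T$ be a sufficiently long sequence of elements that is independent in a tangle of a ternary matroid $N$. Then $N$ has a minor whose ground set is a subsequence of $T$ containing $m$ disjoint $K$-windows, each with $\kappa\ge K/3$ between its halves.*

*Proof.* Choose $s\gg K,m$, and apply Theorem 2.4 to obtain a much larger grid minor $G=N/C\backslash D$. Since the dual of a grid contains a grid, we may assume by duality that $D$ contains an $s$-subset $S$ of $T$. We use the standard fact that in a grid, with or without a central hole, one side of a separation of order at most $s$ has $O(s^2)$ edges.

Remove the elements outside $E(G)$ and outside the current tangle closure of $S$, one at a time, as prescribed by $C$ and $D$. By Lemma 2.3, $S$ remains independent. In the resulting matroid $N_0$, the set $Z=E-E(G)$ has $\lambda(Z)=O(s^2)$.

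Represent $N_0$ so that the column of each edge is its incidence vector followed by a *gain* vector. The row of each vertex has a *label*, its restriction to $Z$. The labels, and the total gains of cycles, span spaces of dimension at most $\lambda(Z)$. So there are a large $n$ and a much larger square of $G$ in which every $n\times n$ subsquare spans the same two spaces as the whole square.

Work in the central subsquare. Apply the product Ramsey theorem to the partial sums of face gains, and then to the partial sums of labels. By contracting forests and deleting non-bridges, we obtain a large grid $H$ in which all face gains and all interior labels are zero, and which is joined to its surroundings by many disjoint paths. Call the resulting minor $N_1$.

We claim that $\kappa_{N_1}(S,E(H))=s$. Otherwise some $P\supseteq S$ avoids $H$ and has $\lambda(P)<s$. Then $P$ has few edges outside the central subsquare, so it avoids a surrounding ring of width $3n$. Let $O$ consist of this ring and all edges inside it.

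A subsquare of the ring can cancel the label of any inner vertex and the gain of any inner cycle. So every inner edge that is not a loop of the graph lies in a cocircuit contained in $O$. Likewise every inner edge that is not a bridge lies in a circuit contained in $O$. Hence contracting non-loops and deleting non-bridges inside the ring preserves $\lambda(O)$. All inner edges can be removed in this way, so $\lambda(O-P)\ge\lambda(O)$. Submodularity gives $\lambda(P-O)<s$. By (2.1) this also holds in $N_0$, where $P-O$ is small. This contradicts the independence of $S$.

By Theorem 2.1 there is a minor on $E(H)\cup S$ that retains $H$, in which $S$ is an independent set spanned by the boundary of $H$. Express $S$ in terms of the edges of a spanning path of the boundary, and apply Theorem 2.7 and the Erdős–Szekeres theorem. We get elements $t_j$, monotone in $T$, and edges $x_j$, monotone along one side of $H$.

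Contract the other edges of the path, and the $x_j$ with $j$ odd. Each remaining $x_j$ is now a multiple of $t_{j+1}-t_j$ or of $t_j-t_{j-1}$. Divide the $t_j$ into windows. In each window, contract nested paths of $H$ so as to fold the boundary about the centre. The spans of the two halves then meet in dimension at least $K/2-2\geq K/3$. Finally delete all other elements. ∎

**Lemma 5.5.** *There is a $\theta_0$ such that no set of $\theta_0$ forced columns is independent in a tangle.*

*Proof.* Take counterexamples $T$ of unbounded size. The *profile* of a generic row is its restriction to $T$. A pivot in a null row changes no profiles.

Let $y$ be a null column. Pivoting on $(r,y)$, with $r$ generic, turns each generic row having the same entry in $y$ into a null row, which must vanish on $T$. So the generic rows with entry $1$ share a profile, and so do those with entry $-1$. If $r$ has profile $\pi$ and the other profile is $\pi'$, then the pivot retains $\pi$, and gives the rows with the opposite entry the profile $-\pi-\pi'$.

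The columns of $T$ are distinct. By Theorem 2.7 and Lemma 4.1 there are long layouts of two adjacent letters whose columns lie in $T$. Consider all patterns that have arbitrarily long layouts in cores of the counterexamples, with all columns main and in $T$. Choose one, $\Pi$, with the most inequivalent main letters.

In a very long layout of $\Pi$, take every second element of letter $z$. Choose $m_0$ long intervals of these elements, called *stretches*, each preceded by a reserved cell. A stretch is *clean* if each generic row changes value at most once along it. It is *defective* if some generic row takes an inner value different from its values at both ends. Shorten each stretch that is not clean, so that it becomes defective. We *protect* the following profiles:

- those of the rows in the reserved cells;
- for each stretch, two profiles that change value only after its first element, and only before its last element;
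- for each defective stretch, a profile that shows this.

For a suitable constant $m_0$, no core contains the protected profiles with all stretches defective. Otherwise add to each reserved cell the three protected rows of its stretch, and its first, offending and last columns $x,x',x''$. Homogenize. By maximality these three columns are equivalent. By Lemmas 4.1 and 4.3, each of the three rows takes on them just its two values from $U$ and $W$. So each row gives directed paths from one side of its partition to the other. The partitions are $x\mid x'x''$, $xx'\mid x''$ and $x'\mid xx''$. However they are oriented, there is a directed cycle, contrary to Lemma 4.3.

Apply degenerate pivots that retain all protected profiles. When a stretch first ceases to be clean, the new profile $-\pi-\pi'$ changes value exactly twice along it. So the stretch is defective, and we protect this profile too. Hence we can reach a witness in which some stretch is clean, and remains clean under all further such pivots. The number $b$ of protected profiles is bounded independently of the lengths of the stretches.

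Apply Lemma 5.4 to this stretch, with $K>6k_0+12$ and with $m$ given by Lemma 5.3 for $K$ and $2b$. Write the minor as $N/C\backslash D$ with $C$ independent. Perform the following steps for as long as possible.

- Remove a null row as prescribed by $C$ and $D$, pivoting first if necessary.
- If there are no null rows, take a null column $y$. Its fundamental circuit contains an element of $D$. Delete that element, pivoting first if it is a row, provided that no protected profile is lost.

These steps preserve the span of the profiles. So in the final system the stretch is clean, and its columns are still distinct. In particular it has the rows $s_i$ required by Lemma 5.3.

There are now no null rows. Each null column meets all rows of some protected profile $\pi$, and some rows of one other profile. Suppose that two null columns $y,y'$ belong to the same $\pi$, have other profiles $\pi_1,\pi_2$, and have incomparable supports. After a pivot in $y$ on a row of profile $\pi$, the column $y'$ meets the profiles $\pi$, $-\pi-\pi_1$ and $\pi_2$. It meets at most two, so $\pi+\pi_1+\pi_2=0$. This cannot hold for every pair among three columns. So at most $2b$ null columns cover the supports of all the others.

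Lemma 5.3 now gives a set of connectivity at most $2k_0$, in the whole final system, that separates the halves of a window. But $N/C\backslash D$ is a minor of this system, and $K/3>2k_0$. ∎

*Proof of Theorem 3.1.* By duality and passing to a subset, we may assume that $T$ consists of columns. Consider the connectivity function $S\mapsto\kappa(S,T-S)$ on $T$. A tangle of order $\theta_0$ for this function would induce a tangle of $N$ in which $T$ has rank $\theta_0$, contrary to Lemma 5.5. So a branch-decomposition gives a long chain $T_1\subset T_2\subset\dots\subset T_n$ with $\kappa(T_i,T-T_i)<\theta_0$.

By Ramsey's theorem we may assume that $\kappa(T_i,T-T_j)=\ell$ for all $i<j$. Minimum separations for the pairs $(T_{2i},T-T_{2i+1})$ are then minimum for $(T_1,T-T_n)$, and so are their unions. Apply Lemma 5.2 to the successive unions. ∎

## 6 The algorithm

We first show how to find harmless removals when the branch-width is small.

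**Lemma 6.1.** *For each $\theta$ there is a $q$ with the following property. Let $N$ be a represented ternary matroid with no tangle of order $\theta$, and let $F\subseteq E$. If $|E|$ is large in terms of $\theta$ and $|F|$, then we can find in polynomial time a set $P\subseteq E-F$ with $|P|\le q$, and a removal that is harmless for $P$.*

*Proof.* For subspaces $V,V'$ of $\langle P\rangle\cap\langle E-P\rangle$, put
$$\tau_P(V,V')=\min\{\dim(V+\langle P_1\rangle)+\dim(V'+\langle P_2\rangle)\}-r(P),$$
where the minimum is over the partitions $(P_1,P_2)$ of $P$. This number lies between 0 and $\lambda(P)$. Each $\kappa$ in Definition 2.2 is such a value plus a term that does not depend on the partition.

Deleting $x$ corresponds to omitting it from both sides. Contracting $x$ corresponds to putting it on both sides and subtracting 1. Neither increases the minimum. If all minima are unchanged, then the removal is harmless. We can test this for all $P$ of bounded size, so only existence is at issue.

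A branch-decomposition displays a long chain of sets of bounded size that avoid $F$. As in the proof of Theorem 3.1, we get a long chain of sets $P_i$ with $\lambda(P_i)=\kappa(P_i,E-P_j)=\ell$ for $i<j$. Choose $i<j$ such that the values of $\tau_{P_i}$ and of $\tau_{P_j}$ have the same sum.

Theorem 2.1 removes $P_j-P_i$ in a way that identifies the two $\ell$-dimensional boundary spaces, and so turns $\tau_{P_j}$ into $\tau_{P_i}$. No value increases along the way, so no value changes. The first of these removals passes the test for $P_j$. ∎

**Theorem 6.2.** *There is a polynomial-time algorithm that decides whether a system agrees, where $M$ is given by a rank oracle.*

*Proof.* Check that some basis of $N$ is a basis of all four matroids. Consider the minors on its first $i$ rows and first $j$ columns, in lexicographic order. If the earlier ones agree, then the current one is rooted at its last column and last row. So it suffices to treat rooted systems.

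Choose $\theta\gg k\gg c$. The algorithm repeatedly *proposes* a removal, and branches: it either performs the removal or *marks* the element. It also *freezes* certain sets. It works in two stages.

*Stage 1.* While $N$ has a tangle of order $\theta$, run the following *phase*. Choose $P$ with $\lambda(P)<k$ such that $P$ is large in some tangle of order $\theta$, and all such tangles have the same truncation to order $k$.

If there is only one truncation, take $P=E$. Otherwise take a smallest set $P$ among those given by Theorem 2.6 for pairs of truncations. Say that $P$ is large in $\mathcal T_1$ and small in $\mathcal T_2$. Suppose that it is also large in $\mathcal T_3$. Take a minimum separation between $\mathcal T_1$ and $\mathcal T_3$, and let $Z$ be its side that is small in $\mathcal T_2$. Then $\lambda(Z\cup P)\ge\lambda(P)$. So $Z\cap P$ is a minimum separation between $\mathcal T_1$ and $\mathcal T_3$ that is smaller than $P$, a contradiction.

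As long as $P$ is large in some tangle of order $\theta$, choose $x$ outside the closure, in that tangle, of the union of $E-P$, the roots, the marks and the frozen sets. Propose the removal given by Theorem 2.5 for order $k$, which we identify using Theorem 2.6. It preserves the uniqueness of the truncation. When no such tangle remains, the phase ends, and we freeze $P$ if a mark was made during it.

Abandon the branch if a phase makes $c$ marks, or if $c$ phases make marks. Frozen sets are small in all later tangles of order $\theta$. So the union above has rank at most $(c+1)k+c^2+2<\theta-1$, and $x$ always exists.

*Stage 2.* Now there is no tangle of order $\theta$. Forget all marks and frozen sets. Use Lemma 6.1 to propose a removal that is harmless for a set $P$ avoiding the roots and the frozen sets. If the element is marked, freeze $P$. Abandon the branch after $c$ marks. When only boundedly many elements remain, compare the four matroids directly.

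Each branch has length $O(|E|)$ and makes at most $c^2+c$ marks, so there are polynomially many branches. We report disagreement if some branch finds it, and such a report is clearly correct.

Conversely, suppose that the system does not agree. Follow the branch that marks an element exactly when the proposed removal would make the system agree. Its marks are forced, and they remain forced in later minors. We show that this branch is not abandoned.

The marks of a single phase are independent in the common truncation, and remain so by Lemma 2.3. By the same lemma, removing one of them preserves all connectivities between sets of the others.

The wrong removal of the first mark of a phase is harmless for the set obtained from $P$ by dropping the earlier marks. It remains so during the phase, by Lemma 2.3, and afterwards, because $P$ is frozen. The marks of all other phases lie outside this set.

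In Stage 2, the wrong removal of each mark is harmless for a frozen set that contains no other mark.

In each of these three situations, $c$ marks would contradict Theorem 3.1. So the branch reaches its end and finds the disagreement. ∎

*Proof of Theorem 1.4.* We can decompose $M$ along direct sums and 2-sums in polynomial time [2], and $M$ is near-regular if and only if all parts are. So assume that $M$ is 3-connected.

For a basis $B$, let $M[Z]$ be obtained by contracting $B-Z$ and deleting the other elements outside $Z$. By Tutte's Wheels and Whirls Theorem, we can find $B$ and an ordering $x_1,\dots,x_n$ such that each $M[x_1,\dots,x_i]$ is at most one removal away from a 3-connected matroid.

A 3-connected ternary matroid has at most $q-2$ inequivalent representations over GF($q$), for $q>2$ [25]. Each minor $M[x_1,\dots,x_i,x_j]$ is at most two removals away from a 3-connected matroid. So if it is near-regular, it has boundedly many representations over our three fields, up to scaling.

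We list all triples of representations of $M[x_1,\dots,x_j]$, up to scaling, by induction on $j$. For each triple for $j-1$, fill in the line $x_j$ one entry at a time. Keep the choices that represent $M[x_1,\dots,x_i,x_j]$, which we test by Theorem 6.2. Each $M[x_1,\dots,x_i]$ has at most two components, so only boundedly many scalings fix its matrices. Hence all lists have bounded size. By Theorem 1.2, $M$ is near-regular if and only if the last list is nonempty. ∎

If $M$ is near-regular, then one more application of Theorem 6.2 to each 3-connected part decides whether it equals the binary matroid with the same fundamental circuits. So we have also proved Theorem 1.1 without Seymour's Decomposition Theorem.

## 7 Conjectures

The exponent in Theorem 1.4 comes from Ramsey arguments and the grid theorem, and we have not estimated it. We expect that much less is needed.

**Conjecture 7.1.** *Near-regular matroids on $n$ elements can be recognized in polynomial time with $O(n^3)$ rank evaluations.*

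Mayhew, Whittle and Van Zwam also conjectured that near-regular signed-graphic matroids are polynomial-time recognizable. Since our algorithm produces a verified ternary representation, it reduces that conjecture to a question about matrices, which we have not addressed here.
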